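\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\newtheorem{examp}[propo]{Example}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\df}[1]{{\bf #1}}

\title{A bound for the moduli of simplicial arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

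\begin{abstract}
An arrangement of lines in the real projective plane is simplicial if all its chambers are triangles. An old question asks whether every arrangement can be made simplicial by adding finitely many lines. We show that the answer is no: eight generic lines are not contained in any simplicial arrangement. More precisely, we prove that the moduli space of an irreducible simplicial arrangement of rank three is compact and has dimension at most seven, whatever the number of lines.
\end{abstract}

\maketitle

\section{Introduction}

A finite set of linear hyperplanes in $\RR^r$ is called a simplicial arrangement if each of its chambers is a simplicial cone \cite{Mel}. The basic examples are the real reflection arrangements and their restrictions. In rank three, Gr\"unbaum's catalogue \cite{Gr09} and its later additions contain three infinite families and about a hundred sporadic arrangements. It is unknown whether the number of sporadic ones is finite, and a new one with $51$ lines was found recently \cite{Sil}. Classifications exist under additional hypotheses: for crystallographic arrangements \cite{CH,Cu19}, for supersolvable arrangements \cite{CM}, and, up to finitely many exceptions, for arrangements with a linear number of double points \cite{PT}.

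One may try to produce simplicial arrangements by starting with any lines and subdividing the chambers with further lines. This leads to a question which goes back to Gr\"unbaum, cf.\ \cite{Gr72}: \emph{is every arrangement of lines in the real projective plane contained in a simplicial one?} The classifications above do not decide this, since nothing is assumed about the lines that are added. We prove that the answer is negative.

\begin{theor}[Theorem \ref{mainthm}]\label{introA}
Let $a_1,b_1,\ldots,a_8,b_8\in\RR$ be algebraically independent over $\QQ$. Then no simplicial arrangement in $\RR^3$ contains the eight planes $x+a_iy+b_iz=0$. In every rank $r\ge 3$ there are $r+5$ hyperplanes which are not contained in any simplicial arrangement.
\end{theor}

Thus almost no arrangement of eight lines has a simplicial completion. The obstruction comes from a general result on moduli.

\begin{theor}[Theorem \ref{compact} and Corollary \ref{dim7}]\label{introB}
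Let $\Ac$ be an irreducible simplicial arrangement of rank three. Then the space of real arrangements with the same incidences as $\Ac$, taken modulo projective transformations, is compact and has dimension at most $7$.
\end{theor}

For arbitrary line arrangements, the components of these spaces can have the homotopy type of any finite connected complex \cite{Mn}. By Theorem \ref{introB}, there is no such universality for simplicial arrangements. The irreducible members of the catalogue are known to be rigid by a case by case analysis \cite{Cu11,MS}, but we are not aware of an earlier bound which holds for all irreducible simplicial arrangements and is independent of the number of lines.

Our argument has parallels with Cuntz's proof \cite{Cu19} that there are finitely many irreducible crystallographic arrangements in each rank greater than two. He bounds the Cartan entries by looking at an extremal chamber, and he bounds a localization of rank two by means of the convex polygon formed by the neighbouring roots. Since any two roots lie in such a localization, the pigeonhole principle then gives a global bound. We work without a lattice. Our extremal chamber is one of smallest area, and it yields compactness. Cuntz's convex polygon shows that a localization contains at most half of the lines. A count over pairs of lines then gives a global bound for infinitesimal deformations.

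In this last step we use a rescaling and a count of inner products. That method is due to Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY}. The closest earlier work is by Dvir, Garg, Oliveira and Solymosi \cite{DGOS}, who used it to bound the degrees of freedom of point configurations with many evenly distributed collinear triples. A simplicial arrangement may have many double points as well as points of very high multiplicity; these are handled by Proposition \ref{count}.

We do not prove that all irreducible simplicial arrangements are rigid, nor that there are finitely many sporadic ones. Also, Theorem \ref{introA} is about the given lines themselves. It leaves open whether every combinatorial type has \emph{some} realization with a simplicial completion.

Section \ref{sec:real} fixes the notation for arrangements and their moduli, and Section \ref{sec:def} introduces deformations. Localizations are studied in Section \ref{sec:local}, and the two theorems are proved in Section \ref{sec:bounds}. We use no classification and no computer, and we include proofs of the known lemmas that we need.

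\section{Arrangements and realizations}\label{sec:real}

Until Theorem \ref{mainthm}, let $V=\RR^3$. We view planes in $V$ as lines in $\PP(V)$ or as great circles on the unit sphere.

\begin{defin}
An \df{arrangement} $\Ac$ is a finite set of lines in $\PP(V)$. It has \df{rank three} if its lines have no common point. A \df{vertex} is a point $v$ lying on at least two lines of $\Ac$. The \df{localization} at $v$ is $\Ac_v:=\{H\in\Ac\mid v\in H\}$, and $m(v):=|\Ac_v|$ is the \df{multiplicity} of $v$. If $m(v)=2$, then $v$ is a \df{double point}.

Let $\Ac$ have rank three. The vertices divide the lines into \df{edges}, and the components of the complement of the lines are the \df{chambers}. The lines supporting the edges of a chamber are its \df{walls}. We call $\Ac$ \df{simplicial} if every chamber has three walls. It is a \df{near pencil} if all lines but one have a common point, and \df{irreducible} otherwise.
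\end{defin}

An arrangement containing four lines in general position is irreducible.

\begin{lemma}[cf.\ \cite{Mel}]\label{melchior}
If $\Ac$ has rank three, then $\sum_v (m(v)-3)\le -3$, where $v$ runs through the vertices. Equality holds if and only if $\Ac$ is simplicial.
\end{lemma}
\begin{proof}
Let $f_0,f_1,f_2$ be the numbers of vertices, edges and chambers, and let $w(K)\ge 3$ be the number of walls of a chamber $K$. Then $\sum_v m(v)=f_1$, $\sum_K w(K)=2f_1$ and $f_0-f_1+f_2=1$. Hence $\sum_v(m(v)-3)+\sum_K(w(K)-3)=-3$.
\end{proof}

\begin{defin}
A \df{realization} of $\Ac$ is a family of distinct lines in $\PP(V)$, indexed by $\Ac$, in which three lines are concurrent if and only if their indices are. The realizations form a semialgebraic set $\Rc(\Ac)\subseteq\PP(V^*)^{\Ac}$. The \df{moduli space} of $\Ac$ is
\[ \Mc(\Ac):=\Rc(\Ac)/\PGL(V). \]
\end{defin}

\begin{remar}\label{frame}
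By Lemma \ref{melchior}, every realization of an irreducible simplicial arrangement $\Ac$ is irreducible and simplicial. Such an $\Ac$ contains four lines in general position, see Lemma \ref{lines}. Moving them to a standard position identifies $\Mc(\Ac)$ with a semialgebraic set and gives $\Rc(\Ac)\cong\PGL(V)\times\Mc(\Ac)$. In particular, $\dim\Mc(\Ac)=\dim\Rc(\Ac)-8$.
\end{remar}

\begin{examp}
\begin{enumerate}
\item Four lines in general position and two of their three diagonals form the reflection arrangement of type $A_3$. Its moduli space is a point.
\item A near pencil with $n\ge5$ lines is simplicial. Its moduli space has dimension $n-4$ and is not compact. So irreducibility is needed in Theorem \ref{introB}.
\end{enumerate}
\end{examp}

\section{Deformations}\label{sec:def}

For each $H\in\Ac$ we choose a \df{root} $\alpha_H\in V^*$ with kernel $H$, scaled so that one of its three coefficients is $1$. For each vertex $v$ we choose a vector $p_v\in V$ representing it. We write $H^*$ for the two-dimensional space of linear forms on the plane $H$.

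\begin{defin}\label{defo}
A \df{deformation} of $\Ac$ is a family $f=(f_H)_{H\in\Ac}$, $f_H\in H^*$, such that for every vertex $v$ there is a $w\in V$ with
\[ f_H(p_v)=\alpha_H(w)\quad\text{for all } H\in\Ac_v. \]
The deformations form a real vector space $T(\Ac)$, which does not depend on the choice of the $p_v$.
\end{defin}

\begin{lemma}\label{deriv}
Let $F\subseteq\RR$ be the field generated by the coefficients of the roots. Then $\trdeg_\QQ F\le\dim T(\Ac)$.
\end{lemma}
\begin{proof}
The derivations $\partial:F\to\RR$ form a real vector space of dimension $\trdeg_\QQ F$. We may assume $p_v\in F^3$ for all $v$. Applying $\partial$ to $\alpha_H(p_v)=0$ gives $(\partial\alpha_H)(p_v)=\alpha_H(-\partial p_v)$, so the restrictions $f_H:=(\partial\alpha_H)|_H$ form a deformation. If $f_H=0$, then $\partial\alpha_H$ is a multiple of $\alpha_H$. Since one coefficient of $\alpha_H$ is $1$, this multiple is zero. Thus the linear map $\partial\mapsto f$ is injective.
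\end{proof}

\begin{defin}\label{def:U}
Let $S\ne0$ be a subspace of $T(\Ac)$. For $H\in\Ac$, let
\[ U_H:=\{(f\mapsto f_H(p))\mid p\in H\}\subseteq S^*,\qquad d_H:=\dim U_H\in\{0,1,2\}, \]
and put $D(S):=\sum_{H\in\Ac}d_H$. The $U_H$ span $S^*$, so $D(S)>0$. We call $S$ \df{stable} if
\[ \frac{D(S')}{\dim S'}>\frac{D(S)}{\dim S}\quad\text{for all subspaces } 0\ne S'\subsetneq S. \]
\end{defin}

The next lemma is a version of the scaling theorem of Barthe and Forster.

\begin{lemma}[cf.\ \cite{Ba,Fo,BCCT}]\label{scaling}
Let $S$ be stable, $s:=\dim S$ and $D:=D(S)$. Then there is an inner product on $S^*$ for which the orthogonal projections $P_H$ onto the $U_H$ satisfy
\[ \sum_{H\in\Ac}P_H=\frac Ds\,\id. \]
\end{lemma}
\begin{proof}
Let $0\ne E\subsetneq S^*$ be the annihilator of $S'\subseteq S$. Then $D(S')=D-\sum_H\dim(U_H\cap E)$, so stability means that
\begin{equation}\label{stab}
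g(E):=\frac Ds\dim E-\sum_{H}\dim(U_H\cap E)>0 .
\end{equation}
Fix an auxiliary inner product on $S^*$ and a basis of each $U_H$. For a positive definite form $Q$ of determinant $1$ on $S^*$, let $\Phi(Q)$ be the sum of the logarithms of the Gram determinants of these bases with respect to $Q$.

We claim that $\Phi$ attains its minimum. Let $e^{\lambda_1}\le\ldots\le e^{\lambda_s}$ be the eigenvalues of $Q$, so that $\sum_j\lambda_j=0$. Consider a sequence of forms with $\lambda_s-\lambda_1\to\infty$. After passing to a subsequence, orthonormal eigenbases converge to a basis $x_1,\ldots,x_s$. Put $E_j:=\langle x_1,\ldots,x_j\rangle$ and
\[ I_H:=\{j\mid U_H\cap E_j\ne U_H\cap E_{j-1}\}. \]
Write the basis of $U_H$ in terms of $x_1,\ldots,x_s$. The minor of this matrix indexed by $I_H$ is non-zero, as one sees from its echelon form. Hence the corresponding minors for the eigenbases are eventually bounded away from zero, and the Cauchy--Binet formula gives
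\[ \Phi(Q)\ge\sum_H\sum_{j\in I_H}\lambda_j-O(1)=\sum_{j=1}^{s-1}g(E_j)(\lambda_{j+1}-\lambda_j)-O(1). \]
The right hand side tends to infinity by (\ref{stab}). This proves the claim.

Take a minimizing $Q$ as the inner product. If $Y$ is symmetric with trace zero, then the derivative of $\Phi(e^{tY})$ at $t=0$ is $\sum_H\tr(P_HY)$, and it vanishes. Therefore $\sum_HP_H$ is a scalar, and its trace is $D$.
\end{proof}

\section{Localizations}\label{sec:local}

In this section, $\Ac$ is an irreducible simplicial arrangement of $n$ lines.

\subsection{The polygon around a vertex}

\begin{lemma}[cf.\ {\cite[Lem.\ 4.12]{Cu19}}]\label{adjacent}
No edge of $\Ac$ joins two double points.
\end{lemma}
\begin{proof}
Assume that an edge on $H$ joins the double points $H\cap G$ and $H\cap G'$. Both triangles at this edge have the walls $H,G,G'$. On the sphere, their union is a lune bounded by $G$ and $G'$. No line other than $H$ enters this lune, so all other lines pass through $G\cap G'$. Thus $\Ac$ is a near pencil, a contradiction.
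\end{proof}

\begin{lemma}\label{lines}
Let $H\in\Ac$.
\begin{enumerate}
\item\label{l1} $H$ contains at least three vertices, and at least two of them are not double points.
\item\label{l2} The affine plane $\PP(V)\setminus H$ contains a bounded chamber. In particular, $\Ac$ contains four lines in general position.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $\Ac$ has rank three, $H$ contains at least two vertices. Assume that $u,v$ are the only ones. Then every line passes through $u$ or $v$, all other vertices are double points, and $m(u),m(v)\ge3$ by irreducibility. So a line in $\Ac_u\setminus\{H\}$ contains two consecutive double points, contradicting Lemma \ref{adjacent}. The second claim follows from the first one and Lemma \ref{adjacent}.

(2) By (1) there are three pairwise non-parallel lines in this affine plane. If they pass through a point $v$, then by irreducibility some line other than $H$ misses $v$, and this line is parallel to at most one of the three. In any case, three lines of $\Ac$ enclose a bounded triangle. This triangle contains a chamber, and its sides together with $H$ are in general position.
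\end{proof}

The following is the form of Cuntz's convex polygon which remains valid without integrality.

\begin{propo}[cf.\ {\cite[Prop.\ 4.15]{Cu19}}, {\cite[Sect.\ 2.3]{PT}}]\label{half}
Every vertex $v$ satisfies $m(v)\le n/2$. In particular, $n\ge6$.
\end{propo}
\begin{proof}
We work on the sphere. At least two lines miss $v$. Let $C$ be the component of the complement of these $n-m(v)$ lines which contains $v$; it is convex. The lines in $\Ac_v$ cut $C$ into $2m(v)$ chambers of $\Ac$. These are triangles with vertex $v$, so the boundary of $C$ consists of $2m(v)$ edges of $\Ac$.

By convexity, the boundary edges on a given line $H$ are consecutive. A vertex between two such edges is a double point, since every other line through it enters $C$ and therefore passes through $v$. By Lemma \ref{adjacent}, $H$ contains at most two boundary edges. Hence $n-m(v)\ge m(v)$. Finally, $\Ac$ has a vertex of multiplicity at least three by Lemma \ref{lines}.
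\end{proof}

\subsection{Deformations of a localization}

Let $0\ne S\subseteq T(\Ac)$ be a subspace, and use the notation of Definition \ref{def:U}.

\begin{defin}
For a vertex $v$ and $H\in\Ac_v$, let $e_{v,H}\in U_H$ be the linear form $f\mapsto f_H(p_v)$ on $S$. We call $v$ \df{fixed} if $e_{v,H}=0$ for all $H\in\Ac_v$, and \df{moving} otherwise.
\end{defin}

\begin{remar}\label{linear}
By Definition \ref{defo}, the $e_{v,H}$, $H\in\Ac_v$, satisfy every linear relation which holds between the roots $\alpha_H$, $H\in\Ac_v$. So $\alpha_H\mapsto e_{v,H}$ extends to a linear map on the plane spanned by these roots. Any two of the roots are a basis of this plane. Hence, if $e_{v,H}=0$ for two lines $H\in\Ac_v$, then $v$ is fixed.
\end{remar}

\begin{lemma}\label{angles}
Choose any inner product on $S^*$, and let $P_H$ be the orthogonal projection onto $U_H$. If $v$ is a moving vertex and $m:=m(v)$, then
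\[ \sum_{\substack{H,G\in\Ac_v\\ H\ne G}}\tr(P_HP_G)\ \ge\ \frac{m(m-2)}2\ \ge\ \frac{m(m-1)}4+\frac{m-3}2, \]
where the sum is over ordered pairs.
\end{lemma}
\begin{proof}
All summands are non-negative, and $\tr(P_HP_G)\ge\langle x,y\rangle^2$ for unit vectors $x\in U_H$, $y\in U_G$.

Assume first that no $e_{v,H}$ is zero. Normalizing them gives unit vectors $x_1,\ldots,x_m$, which lie in a space of dimension at most two by Remark \ref{linear}. The symmetric matrix $M:=\sum_ix_ix_i^{t}$ has trace $m$ and rank at most two, so
\[ \sum_{i\ne j}\langle x_i,x_j\rangle^2=\tr(M^2)-m\ge\frac{m^2}2-m. \]
Otherwise, by Remark \ref{linear}, exactly one $e_{v,H}$ is zero and the remaining $m-1$ are proportional. Then the sum is at least $(m-1)(m-2)\ge m(m-2)/2$.

The second inequality is equivalent to $(m-2)(m-3)\ge0$.
\end{proof}

It remains to see that enough pairs of lines meet at moving vertices. This is where we use that localizations are small.

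\begin{propo}\label{count}
With $D:=D(S)$ we have
\[ D+\sum_{v\text{ moving}}\left(\frac{m(v)(m(v)-1)}4+\frac{m(v)-3}2\right)>\frac{nD}8. \]
\end{propo}
\begin{proof}
For $i=0,1,2$ let $\Ac_i:=\{H\in\Ac\mid d_H=i\}$, $n_i:=|\Ac_i|$ and $m_i(v):=|\Ac_i\cap\Ac_v|$. Then $D=n_1+2n_2$. A line $H$ with two fixed vertices has $d_H=0$, and a line with one fixed vertex has $d_H\le1$. Therefore
\begin{equation}\label{fixed}
m(v)=m_0(v)+m_1(v)\ \text{ for fixed } v,\qquad \sum_{v\text{ fixed}}m_1(v)\le n_1 .
\end{equation}
Moreover, any two lines of $\Ac_0$ meet at a fixed vertex by Remark \ref{linear}.

We first count ordered pairs of distinct lines. By (\ref{fixed}) and Proposition \ref{half},
\begin{align}
\sum_{v\text{ fixed}}m(v)(m(v)-1)&=n_0(n_0-1)+\sum_{v\text{ fixed}}m_1(v)\big(m(v)-1+m_0(v)\big)\notag\\
&\le n_0(n_0-1)+n_1\Big(\frac n2-1+n_0\Big).\label{tight}
\end{align}
The sum over all vertices is $n(n-1)=n_0(n_0-1)+(n_1+n_2)(n-1+n_0)$. Hence
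\begin{equation}\label{pairs}
\sum_{v\text{ moving}}m(v)(m(v)-1)\ge n_2(n-1+n_0)+\frac{n_1n}2\ge\frac{nD}2-n_2 .
\end{equation}

Next, put $c:=3+\sum_{v\text{ fixed}}(m_0(v)-3)$. Lemma \ref{melchior} for $\Ac$ and (\ref{fixed}) give
\begin{equation}\label{excess}
\sum_{v\text{ moving}}(m(v)-3)=-3-\sum_{v\text{ fixed}}(m(v)-3)\ge-n_1-c .
\end{equation}
A fixed vertex which is not a vertex of $\Ac_0$ contributes a negative term to $c$. So if $\Ac_0$ has rank three, then $c\le0$ by Lemma \ref{melchior} for $\Ac_0$. Otherwise $\Ac_0$ has at most one vertex, and Proposition \ref{half} yields
\begin{equation}\label{pencil}
c\le\max\{3,n_0\}\le\frac n2\le n-n_0=n_1+n_2 .
\end{equation}
In both cases $c\le n_1+n_2$. By (\ref{pairs}) and (\ref{excess}), the left hand side of the claim is at least
\[ n_1+2n_2+\frac14\Big(\frac{nD}2-n_2\Big)-\frac{2n_1+n_2}2=\frac{nD}8+\frac54n_2 . \]

Assume that it is equal to $nD/8$. Then $n_2=0$, $c=n_1=D>0$, and (\ref{tight}) is an equality. Since $c>0$, we are in the situation of (\ref{pencil}), and so $n_0=n_1=n/2$. Equality in (\ref{tight}) now requires a fixed vertex $v$ with $m_1(v)\ge1$ and $m_0(v)=n/2$. This contradicts Proposition \ref{half}.
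\end{proof}

\section{Bounds}\label{sec:bounds}

We begin with the counterpart of the bound for Cartan entries in \cite[Thm.\ 5.2]{Cu19}. It implies that every continuous projective invariant is bounded on the realizations of a given irreducible simplicial arrangement.

\begin{theor}\label{compact}
If $\Ac$ is an irreducible simplicial arrangement of rank three, then $\Mc(\Ac)$ is compact.
\end{theor}
\begin{proof}
Let $\Ac^{(k)}=(H_k)_{H\in\Ac}$, $k=1,2,\ldots$, be realizations of $\Ac$. We have to show that a subsequence converges to a realization after projective transformations. We pass to subsequences without changing the notation.

Fix $Z\in\Ac$. We may assume that $Z_k=Z$ for all $k$, and we take $Z$ as the line at infinity. By Lemma \ref{lines} (\ref{l2}), $\Ac^{(k)}$ has bounded chambers. Choose one of smallest area, and move it to a fixed triangle of area $1$ by an affine transformation. Then
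\begin{equation}\label{area}
\text{every bounded chamber of }\Ac^{(k)}\text{ has area at least }1 .
\end{equation}
We may assume that $H_k$ converges to a line $H_\infty$ for every $H\in\Ac$. Let $\Bc$ be the set of limit lines. It contains $Z$ and the sides of the fixed triangle, so it is irreducible of rank three. We call $L\in\Bc$ \df{simple} if $L=H_\infty$ for exactly one $H\in\Ac$.

\smallskip
(1) \emph{$\Bc$ is simplicial, and each chamber of $\Bc$ is a limit of chambers of $\Ac^{(k)}$, with converging walls and vertices.}

Let $K\subseteq V$ be a chamber of $\Bc$, viewed as an open cone, and let $x\in K$. For large $k$, the point $x$ lies in a chamber $K_k=\{\beta_1^k,\beta_2^k,\beta_3^k>0\}$ of $\Ac^{(k)}$, where the $\beta_i^k$ are linear forms of norm one. We may assume that its walls have the same indices for all $k$ and that $\beta_i^k\to\beta_i$. The $\beta_i$ define lines of $\Bc$ and are positive at $x$, so $K\subseteq\{\beta_1,\beta_2,\beta_3>0\}$. Conversely, every point of this open cone lies in $K_k$ for large $k$, hence in $\overline K$. Thus $K=\{\beta_1,\beta_2,\beta_3>0\}$. Since $\Bc$ has rank three, the $\beta_i$ are linearly independent, and the claim follows.

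\smallskip
(2) \emph{Every line $L\ne Z$ of $\Bc$ is simple.}

Assume that $H_\infty=H'_\infty=L$ with $H\ne H'$. By (1) and Lemma \ref{lines} (\ref{l1}), $L$ contains two vertices $p\ne q$ of $\Bc$ which are not at infinity. Choose $G,G'\in\Ac$ such that $G_\infty$ and $G'_\infty$ cross $L$ at $p$ and $q$, respectively. The point $G_\infty\cap G'_\infty$ is not on $L$. So for large $k$, the lines $G_k$ and $G'_k$ do not meet in a fixed convex neighbourhood of the segment $[p,q]$.

The lines $G_k,G'_k$ cut out a segment on $H_k$ and a segment on $H'_k$, both converging to $[p,q]$. If these two segments are disjoint, then they bound a convex quadrilateral together with $G_k$ and $G'_k$. If they meet, then they bound a triangle together with $G_k$ or $G'_k$. In both cases we obtain a bounded polygon with sides on lines of $\Ac^{(k)}$ whose area is positive and tends to zero. It contains a chamber, contradicting (\ref{area}).

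\smallskip
(3) \emph{Let $u$ be a vertex of a chamber of $\Bc$ whose two walls $H_\infty,H'_\infty$ through $u$ are simple. Then for large $k$, all lines $G_k$ with $u\in G_\infty$ pass through $u_k:=H_k\cap H'_k$.}

Apply (1) to this chamber and to the chamber opposite to it at $u$. Since $H_\infty$ and $H'_\infty$ are simple, both approximating chambers have the walls $H_k,H'_k$ and the vertex $u_k$. Their edges on $H_k$ form an arc which converges to an arc of $H_\infty$ having $u$ in its interior. The only vertex of $\Ac^{(k)}$ in the interior of the approximating arc is $u_k$. If $G\ne H$ and $u\in G_\infty$, then $G_\infty\ne H_\infty$, so $G_k\cap H_k\to u$. Hence $G_k\cap H_k=u_k$ for large $k$.

\smallskip
(4) \emph{The limit is a realization of $\Ac$.}

By (1) and Lemma \ref{lines} (\ref{l1}), $Z$ contains two vertices $u\ne u'$ of $\Bc$ of multiplicity at least three. At each of them, there is a chamber whose two walls through this vertex are different from $Z$, hence simple by (2). If $G_\infty=Z$, then (3) shows that $G_k$ and $Z$ both pass through $u_k$ and $u'_k$. These points are distinct for large $k$, so $G=Z$.

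Thus all lines of $\Bc$ are simple, and (3) applies to every vertex. So three lines which are concurrent in the limit are concurrent in $\Ac$. The converse holds by continuity.
\end{proof}

Compactness already rules out completions which stay within the field of the given lines, for instance those constructed with a ruler.

\begin{corol}\label{ruler}
Let $t\in\RR$ be transcendental. No simplicial arrangement defined over $\QQ(t)$ contains the five planes given by $x$, $y$, $z$, $x+y+z$ and $x+ty$.
\end{corol}
\begin{proof}
Such an arrangement $\Ac$ would be irreducible. In any realization, move the first four planes to the stated position. The fifth one then has the form $x+\tau y=0$, and $\tau$ is a continuous function on $\Mc(\Ac)$. Substituting a real number for $t$ in the roots of $\Ac$ gives a realization for all but finitely many numbers. Hence $\tau$ is unbounded, contradicting Theorem \ref{compact}.
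\end{proof}

For arbitrary completions we need a bound which does not depend on the number of lines.

\begin{theor}\label{b15}
If $\Ac$ is an irreducible simplicial arrangement of rank three, then
\[ \dim T(\Ac)\le15 . \]
\end{theor}
\begin{proof}
Let $n:=|\Ac|$; we may assume $T(\Ac)\ne0$. Among the non-zero subspaces $S\subseteq T(\Ac)$ minimizing $D(S)/\dim S$, choose one of smallest dimension. Then $S$ is stable. Put $s:=\dim S$ and $D:=D(S)$, and take the inner product given by Lemma \ref{scaling}. Any two distinct lines lie in exactly one localization, so
\[ \frac{D^2}s=\tr\Big(\Big(\sum_{H\in\Ac}P_H\Big)^2\Big)=D+\sum_v\sum_{\substack{H,G\in\Ac_v\\H\ne G}}\tr(P_HP_G). \]
The fixed vertices contribute non-negative terms. By Lemma \ref{angles} and Proposition \ref{count}, the right hand side is therefore greater than $nD/8$. The choice of $S$ now gives
\[ \frac{2n}{\dim T(\Ac)}\ge\frac{D(T(\Ac))}{\dim T(\Ac)}\ge\frac Ds>\frac n8 , \]
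and thus $\dim T(\Ac)<16$.
\end{proof}

\begin{corol}\label{dim7}
Let $\Ac$ be an irreducible simplicial arrangement of rank three. Then the coefficients of its roots generate a field of transcendence degree at most $15$, and $\dim\Mc(\Ac)\le7$.
\end{corol}
\begin{proof}
The first claim follows from Lemma \ref{deriv} and Theorem \ref{b15}. Let $d:=\dim\Rc(\Ac)$. In one of the standard affine charts, some coordinate projection of this semialgebraic set to $\RR^d$ has non-empty interior. So there is a realization whose roots have $d$ algebraically independent coefficients. It is irreducible and simplicial by Remark \ref{frame}, hence $d\le15$ and $\dim\Mc(\Ac)=d-8\le7$.
\end{proof}

\begin{theor}\label{mainthm}
Let $r\ge3$, and let $a_1,b_1,\ldots,a_8,b_8\in\RR$ be algebraically independent over $\QQ$. Then no simplicial arrangement in $\RR^r$ contains the $r+5$ hyperplanes
\[ x_1+a_ix_2+b_ix_3=0\quad(1\le i\le8),\qquad x_j=0\quad(4\le j\le r). \]
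\end{theor}
\begin{proof}
Assume that such an arrangement exists, and let $\Ac$ be its restriction to the three-dimensional intersection $x_4=\ldots=x_r=0$. The chambers of $\Ac$ are faces of simplicial cones, so $\Ac$ is simplicial. It contains eight planes in general position and is therefore irreducible. We may take the forms $x_1+a_ix_2+b_ix_3$ as the roots of these planes. Then the coefficients of the roots of $\Ac$ generate a field of transcendence degree at least $16$. This contradicts Corollary \ref{dim7}.
\end{proof}

\begin{remar}
A zonotope is simple if and only if the hyperplanes orthogonal to its edges form a simplicial arrangement. So Theorem \ref{mainthm} also says that a zonotope in $\RR^3$ with eight generic zones is not a Minkowski summand of any simple zonotope in $\RR^3$. We expect that the bound $7$ in Corollary \ref{dim7} can be replaced by $0$. In that case five generic lines would already have no simplicial completion, whereas four always have one.
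\end{remar}

\end{document}
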